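\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumerate}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\var}{\operatorname{var}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}

\title[Compact families of curves of compact type]{Compact subvarieties of the moduli space of curves of compact type}
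\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a compact subvariety of the closed Torelli locus in the complex moduli space $\cA_{g}$ has dimension at most $g-1$, as conjectured by Grushevsky, Mondello, Salvati Manni, and Tsimerman. We deduce that for every $g\geq2$ the largest dimension of a compact subvariety of the moduli space of genus $g$ curves of compact type is $\lfloor 3g/2\rfloor-2$.
\end{abstract}

\maketitle

\section{Introduction}

The largest dimension of a compact subvariety of a moduli space measures how far the objects that it classifies can vary without degenerating. Diaz proved in \cite{[Di]} that for the moduli space $\cM_{g}$ of smooth complex curves of genus $g$ this dimension is at most $g-2$. For the larger space $\cM_{g}^{\ct}$ of curves of \emph{compact type}, i.e., of stable curves whose Jacobian is an abelian variety, his theorem leads to the bound $2g-3$. In positive characteristic the latter value is attained by the curves of $p$-rank zero, see \cite{[FvdG]}. Over $\CC$ it is not attained when $g\geq3$, since Keel and Sadun lowered the bound to $2g-4$ in \cite{[KS]}. In this paper we determine the exact value over $\CC$ in every genus.

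Let $\cA_{g}$ be the moduli space of principally polarized complex abelian varieties of dimension $g$. The Torelli map $\cM_{g}^{\ct}\to\cA_{g}$ is proper, and its image $\cT_{g}$ is the \emph{closed Torelli locus}. We write $\operatorname{mdc}(Y)$ for the maximal dimension of a compact subvariety of a variety $Y$. Grushevsky, Mondello, Salvati Manni, and Tsimerman obtained the following result in Theorem~B and Corollary~C of \cite{[GMST]}.

\begin{thm} \label{known}
We have $\operatorname{mdc}(\cA_{g})=\max\big\{g-1,\big\lfloor\lfloor g/2\rfloor^{2}/4\big\rfloor\big\}$. Moreover, $\operatorname{mdc}(\cT_{g}) \leq g-1$ for $2 \leq g\leq15$, and $\operatorname{mdc}(\cM_{g}^{\ct})=\lfloor 3g/2\rfloor-2$ for $2 \leq g\leq23$.
\end{thm}

In Section~1.4 of that reference they conjecture that the last two assertions hold for all $g\geq2$. They also report that such a bound had been claimed by Krichever in \cite{[Kr]}, with a proof containing a gap that was never repaired. For large $g$ the best upper bound known to us is still the one of Keel and Sadun.

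The restrictions on $g$ in Theorem \ref{known} are caused by compact Shimura subvarieties of $\cA_{g}$, whose dimension can grow quadratically with $g$. Excluding such varieties from $\cT_{g}$ would not be enough. One has to bound the dimension of their intersections with $\cT_{g}$, and these intersections are automatically compact.

\smallskip

Our approach is local, and uses real instead of rational Hodge structures. Consider a family of curves of genus $g$ over a ball $B$, and identify the groups $H^{1}(C_{t},\CC)$ of its fibers with one another. A subspace $U$ of this group that lies in $H^{1,0}(C_{t})$ for all $t$ is a space of holomorphic differentials with constant periods. We call $U$ \emph{primitive} on $C_{t}$ if it is not pulled back under a map of degree at least 2 from $C_{t}$ to another curve. Our first result, Theorem \ref{local}, says that if $U$ is primitive, $\dim U\geq2$, and the map $B\to\cM_{g}$ has discrete fibers, then
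\begin{equation} \label{localint}
\dim B \leq g-\dim U.
\end{equation}

On the other hand, we show in Proposition \ref{summand} that the cohomology of a non-isotrivial compact family of simple abelian varieties has a real summand, of some rank $2k\geq4$, whose Hodge structure depends on at most $k-1$ parameters. For families that are Hodge generic in a non-compact Shimura variety this follows from a theorem of \cite{[GMST]}. In the compact case we obtain the summand from Satake's classification and a Hasse principle. Fixing the Hodge structure of the summand costs at most $k-1$ dimensions and produces $k$ differentials with constant periods. If they span a primitive space, then \eqref{localint} gives the bound $(k-1)+(g-k)=g-1$. If they do not, then our curves cover curves of smaller genus and we can argue by induction. This leads to our main result.

\begin{thm} \label{main}
Let $g\geq2$ and $n\geq0$.
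\begin{enumerate}[$(i)$]
\item Every compact subvariety of $\cT_{g}$ has dimension at most $g-1$.
\item We have $\operatorname{mdc}(\cM_{g,n}^{\ct})=\lfloor 3g/2\rfloor-2+n$.
\item Let $Z\subseteq\cM_{g,n}^{\ct}$ be an irreducible compact subvariety of this dimension. Then all the components of a general curve in $Z$ have genus 2, except for exactly one component of genus 1 or 3 when $g$ is odd.
\end{enumerate}
\end{thm}

Part $(i)$ can be refined when the Jacobians have a constant factor, see Theorem \ref{families}. We do not claim that part $(i)$ is sharp for $g\geq4$. The lower bound given in \cite{[GMST]} is $\operatorname{mdc}(\cT_{g})\geq\lfloor2g/3\rfloor$.

The examples attaining the bound in part $(ii)$, and the observation that part $(i)$ implies part $(ii)$ for $n=0$, are due to \cite{[GMST]}. That paper also combines Satake's list with Hasse principles, in order to find the largest compact Shimura subvarieties of $\cA_{g}$. Loci on which a differential has constant periods were used in \cite{[GK]} for a proof of Diaz's theorem. For the differentials of a fixed abelian surface, \eqref{localint} is the familiar bound $g-2$ for the moduli of curves on that surface. Our proof of \eqref{localint} draws on the treatment of normal sheaves in \cite{[AC]}, the adjoint forms of \cite{[CP]}, the local form of the Castelnuovo--de Franchis theorem used in \cite{[GST]} and \cite{[PT]}, an exact sequence from \cite{[La]}, and a trace argument that generalizes the rigidity of hyperelliptic curves in abelian varieties from \cite{[Pi]}.

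\smallskip

Section \ref{Abelian} collects the known results on families of abelian varieties that we use. Section \ref{Real} constructs the real summand, and Section \ref{Periods}, which is independent of the previous two, establishes \eqref{localint}. The two ingredients are put together in Section \ref{Dimensions}.

\section{Families of Abelian Varieties \label{Abelian}}

This section fixes the terminology and states the results from the literature on which Section \ref{Real} depends. These are Theorems \ref{Satake}, \ref{noncompact}, and \ref{Hasse}.

\subsection{Bounded Variations}

Let $S$ be a smooth irreducible complex variety. By a \emph{variation} on $S$ we mean the rational variation of Hodge structure $V$ on the first cohomology of a polarized family of abelian varieties over $S$. Let $2h$ be its rank. After a finite \'{e}tale cover of $S$ and an isogeny, the family is principally polarized, and we denote by $Z(V)$ the closure of the image of the base in $\cA_{h}$. The dimension of $Z(V)$ is the maximal rank of the period map of $V$, and we denote it by $\var(V)$.

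\begin{defn} \label{bounded}
The variation $V$ is \emph{constant} if $\var(V)=0$, and \emph{bounded} if $Z(V)$ is compact. It is \emph{simple} if its fiber over a very general point is a simple rational Hodge structure.
\end{defn}

Poincar\'{e}'s reducibility theorem for the geometric generic fiber shows that every variation becomes a direct sum of simple ones on an \'{e}tale cover of a dense open subset of $S$.

\begin{lem} \label{inherit}
Boundedness does not depend on the choices made in defining $Z(V)$. It is inherited by subvariations and by pullbacks.
\end{lem}

\begin{proof}
The variety $Z(V)$ is non-compact precisely when some algebraic curve in the base has an image that approaches the boundary of the Satake compactification. Hence $V$ is bounded if and only if the pullback of the family to every smooth curve has potentially good reduction at all the punctures of that curve. This condition is stable under pullback, and it passes to isogeny factors by Section~1 of \cite{[ST]}.
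\end{proof}

\subsection{Mumford--Tate Groups}

We trivialize $V$ over a small ball $B \subseteq S$, and write $V$ also for the resulting rational vector space. Let $G\subseteq\operatorname{GL}(V)$ be the generic Mumford--Tate group, and let $\widetilde{G}$ be the simply connected cover of its derived group. We denote the non-compact simple factors of $\widetilde{G}_{\RR}$ by $G_{1},\ldots,G_{s}$, and their Hermitian symmetric domains by $X_{1},\ldots,X_{s}$. The period map takes $B$ holomorphically into $X=X_{1}\times\cdots\times X_{s}$. The following description of $V_{\CC}$ goes back to \cite{[Sa]}, see Sections 1.3 and 2.3 of \cite{[De]}.

\begin{thm} \label{Satake}
Every $\QQ$-simple factor of $\widetilde{G}$ has the form $\operatorname{Res}_{F/\QQ}H$, where $F$ is totally real, and $H$ is absolutely simple and non-compact at some real place. On each irreducible constituent of the $\widetilde{G}_{\CC}$-module $V_{\CC}$, at most one of the groups $G_{i}$ acts non-trivially. It then acts by a multiple of a representation $\rho$ from the following table:
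\[\begin{array}{l|c|l|c}
G_{i} & \dim X_{i} & \rho & \dim\rho \\ \hline
\operatorname{SU}(p,q),\ m=p+q\geq3 & pq & \text{standard or its dual} & m \\
\operatorname{Sp}_{2l}(\RR),\ l\geq1 & l(l+1)/2 & \text{standard} & 2l \\
\operatorname{Spin}^{*}(2l),\ l\geq5 & l(l-1)/2 & \text{standard} & 2l \\
\operatorname{SU}(m-1,1) & m-1 & \bigwedge^{j},\ 2 \leq j \leq m-2 & \binom{m}{j} \\
\operatorname{Spin}(l,2),\ l\geq5 & l & \text{spin or half-spin} & 2^{\lfloor(l+1)/2\rfloor}
\end{array}\]
\end{thm}

Observe that in every row we have
\begin{equation} \label{quarter}
\dim X_{i}\leq(\dim\rho)^{2}/4.
\end{equation}

The image of $X$ in $\cA_{h}$ is the smallest special subvariety containing $Z(V)$. By Godement's criterion (see Section~4.5 of \cite{[PR]}), it is non-compact if and only if $\widetilde{G}$ is isotropic over $\QQ$. For this situation we use the next result, which is proved in \cite{[GMST]} by means of the Ax--Schanuel theorem, and appears as case (i) in Section~1.6 there.

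\begin{thm} \label{noncompact}
Let $Z\subseteq\cA_{h}$ be a compact irreducible subvariety. Assume that the smallest special subvariety containing $Z$ is non-compact, and that the universal family over it is not isogenous to a product. Then $\dim Z \leq h-1$.
\end{thm}

In particular, if $V$ is simple and bounded and $\widetilde{G}$ is isotropic, then $\var(V) \leq h-1$. We shall detect isotropy using Satz~4.3.3 of \cite{[Ha]}.

\begin{thm} \label{Hasse}
Let $Y$ be a projective homogeneous variety under a connected semisimple group over a number field $F$. If $Y$ has a point over every completion of $F$, then it has a point over $F$.
\end{thm}

\section{Real Summands with Few Moduli \label{Real}}

We keep the notation of Section \ref{Abelian}, and assume that $V\neq0$. Our goal here is Proposition \ref{summand}, which is the only way in which compactness restricts the families of smooth curves considered later.

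For $1 \leq i \leq s$ set $W_{i}=\operatorname{Lie}(G_{i})V_{\RR}$, and let $W_{0} \subseteq V_{\RR}$ be the space of vectors that are fixed by all the groups $G_{i}$. Theorem \ref{Satake} gives a decomposition
\begin{equation} \label{decomp}
V_{\RR}=W_{0} \oplus W_{1}\oplus\cdots\oplus W_{s},
\end{equation}
in which $G_{j}$ acts trivially on $W_{i}$ for $j \neq i$. The summands are stable under the identity component of $G(\RR)$. They are therefore polarized real Hodge substructures at every point of $X$, and we write $\dim W_{i}=2k_{i}$. The Hodge structure on $W_{0}$ is the same at all the points of $X$, and for $i\geq1$ the one on $W_{i}$ depends only on the coordinate in $X_{i}$.

\begin{lem} \label{isotropic}
Assume that $W_{0}=0$, and that $\dim X_{i} \geq k_{i}$ for every $1 \leq i \leq s$. Then $\widetilde{G}$ is isotropic over $\QQ$.
\end{lem}

\begin{proof}
An irreducible constituent of $V_{\CC}$ is a tensor product of irreducible representations of the simple factors of $\widetilde{G}_{\CC}$. Suppose that some constituent has at least two non-trivial tensor factors, and let $\rho$ be a non-trivial one of minimal dimension. Since $V$ is defined over $\QQ$, its constituents are permuted by $\operatorname{Aut}(\CC)$. By the first assertion of Theorem \ref{Satake} we may thus assume that $\rho$ is a representation of some $G_{i}$. Then $2k_{i}\geq(\dim\rho)^{2}$, and \eqref{quarter} gives $\dim X_{i}<k_{i}$, contrary to our assumption. Hence every constituent is a representation of a single simple factor. Each simple factor acts non-trivially on some constituent, so the vanishing of $W_{0}$ shows that $\widetilde{G}_{\RR}$ has no compact factor.

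We next exclude the last two rows of the table. If $\rho$ occurs in $W_{i}\otimes\CC$ then $2k_{i}\geq\dim\rho$. As $W_{i}$ carries an invariant symplectic form, we even have $k_{i}\geq\dim\rho$ unless $\rho$ is symplectic. For $m=4$ the representation $\bigwedge^{2}$ is orthogonal, so that $k_{i}\geq6>3$, and for $m\geq5$ the fourth row gives $k_{i} \geq m(m-1)/4>m-1$. In the fifth row $\rho$ is not symplectic for $5 \leq l\leq8$, so that $k_{i}\geq2^{\lfloor(l+1)/2\rfloor}>l$, and for $l\geq9$ we have $k_{i}\geq2^{\lfloor(l-1)/2\rfloor}>l$. All of these inequalities contradict $\dim X_{i} \geq k_{i}$.

Now fix a $\QQ$-simple factor $\operatorname{Res}_{F/\QQ}H$ of $\widetilde{G}$. At every real place $H$ is one of the groups in the first three rows, and the row is determined by the Dynkin diagram of $H$. If $H$ is a split symplectic group then we are done. Otherwise the classification of classical groups (see Section~2.3 of \cite{[PR]}) shows that $H$ is isogenous to the special unitary group of a Hermitian or skew-Hermitian form on $D^{r}$, where $D$ is a division algebra with involution, of some degree $\delta$ over its center. Over that center, the irreducible representation $D^{r}$ is a form of $\delta$ copies of the standard representation. Hence the multiplicity of the standard representation of each real factor in $V_{\CC}$ is divisible by $\delta$.

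Let $Y$ be the $F$-variety of totally isotropic $D$-submodules of rank 1 in $D^{r}$. We will see in each case that $r\geq3$, so that $Y$ is a variety of proper parabolic subgroups of $H$, and that $Y$ has a point over every completion $F_{v}$. For the facts about forms over local fields see Chapters 6 and 10 of \cite{[Sch]}.

In the first row, the center of $D$ is a totally imaginary quadratic extension $K$ of $F$, and $m=r\delta$. Both the standard representation and its dual occur in $W_{i}\otimes\CC$, so the signature $(p,q)$ at every real place satisfies $pq \geq k_{i}\geq\delta m$. It follows that $\min\{p,q\}>\delta$, and since $pq \leq m^{2}/4$, also that $r\geq4$. If $v$ splits in $K$, then $H$ becomes $\operatorname{SL}_{r}$ over a completion of $D$, and a flag of free submodules of ranks 1 and $r-1$ gives a point of $Y$. If $v$ does not split in $K$, then $D$ splits over $K_{v}$. By Morita equivalence, a point of $Y$ is then a $\delta$-dimensional isotropic subspace of an $m$-dimensional Hermitian space over $K_{v}$. The Witt index of this space is $\min\{p,q\}>\delta$ if $v$ is real, and is at least $(m-2)/2\geq\delta$ if $v$ is finite, so such a subspace exists.

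In the second row, $D$ is a quaternion algebra that is split at all the real places, and the form is Hermitian of rank $r=l$. The inequality $l(l+1)/2 \geq k_{i}\geq2l$ gives $l\geq3$. At a place where $D$ splits we need an isotropic plane in a symplectic space of dimension $2l$, which exists. The other places are finite, and there every quaternionic Hermitian form of rank at least 2 is isotropic.

In the third row, $D$ is a totally definite quaternion algebra, and the form is skew-Hermitian of rank $r=l\geq5$. A place where $D$ splits is finite, and there we need an isotropic plane in a quadratic space of dimension $2l\geq10$, which again exists. At the other places, real or finite, every skew-Hermitian form of rank at least 4 is isotropic.

Theorem \ref{Hasse} now provides a point of $Y$ over $F$. Thus $H$ is isotropic, and so is $\widetilde{G}$.
\end{proof}

\begin{prop} \label{summand}
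Let $V$ be a simple, bounded, non-constant variation, trivialized over a ball $B$. Then there is a subspace $W \subseteq V_{\RR}$, of dimension $2k$ with $k\geq2$, which is a Hodge substructure at every point of $B$, and whose period map has rank at most $k-1$ on $B$.
\end{prop}

\begin{proof}
Since $V$ is not constant, the group $\widetilde{G}$ is non-trivial. Its invariants in $V$ form a proper rational Hodge substructure, which vanishes because $V$ is simple.

Assume first that $W_{0}\neq0$ in \eqref{decomp}. Then the product of the compact factors of $\widetilde{G}(\RR)$ acts non-trivially on $W_{0}$. A compact connected semisimple group has no non-trivial real representation of dimension 2, so that $k_{0}\geq2$, and we take $W=W_{0}$. Next, if $\dim X_{i}<k_{i}$ for some $i\geq1$, then $k_{i}\geq2$ and we take $W=W_{i}$. In the remaining case Lemma \ref{isotropic} and Theorem \ref{noncompact} give $1\leq\var(V) \leq h-1$, and we take $W=V_{\RR}$.
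\end{proof}

\section{Families of Curves with Constant Periods \label{Periods}}

In this section we prove the inequality \eqref{localint}. We first embed the tangent space of the base into a space of sections of a normal bundle, and then count these sections using the Gauss map.

\subsection{The Normal Bundle}

We write $K_{C}$ for the canonical bundle of a smooth projective curve $C$.

\begin{defn} \label{primitive}
A subspace $U \subseteq H^{0}(C,K_{C})$ is \emph{primitive} if there is no morphism $\pi:C \to C'$ of degree at least 2 onto a smooth curve such that $U\subseteq\pi^{*}H^{0}(C',K_{C'})$.
\end{defn}

Let $f:\cC \to B$ be a holomorphic family of smooth projective curves $C_{t}$ of genus $g$ over a ball. We identify the groups $H^{1}(C_{t},\CC)$ with $H^{1}(\cC,\CC)$.

\begin{thm} \label{local}
Assume that the map $B\to\cM_{g}$ has discrete fibers. Let $U \subseteq H^{1}(\cC,\CC)$ be a subspace of dimension $u\geq2$ which, for every $t \in B$, is a primitive subspace of $H^{0}(C_{t},K_{C_{t}})$. Then $\dim B \leq g-u$.
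\end{thm}

We keep these assumptions until the theorem is proved. Replacing $B$ by any ball inside it affects neither the assumptions nor the conclusion, and we refer to this as \emph{shrinking} $B$.

We may thus assume that $f$ has a section $o$. For $\omega \in U$, let $\omega_{t}$ be the corresponding differential on $C_{t}$. The integral $\int_{o(t)}^{x}\omega_{t}$ is a multivalued holomorphic function on $\cC$ whose branches differ by constants. Its differential is a closed holomorphic 1-form on $\cC$ that restricts to $\omega_{t}$ on each fiber. Letting $\omega$ vary, we obtain a closed holomorphic 1-form $\Omega$ on $\cC$ with values in the dual space $U^{*}$.

Fix $t$, and write $C=C_{t}$. Let $M \subseteq K_{C}$ be the invertible subsheaf generated by $U$, and define the vector bundle $N$ on $C$ by the exact sequence
\begin{equation} \label{Ndef}
0 \to M^{-1} \to U^{*}\otimes\cO_{C} \to N\to0.
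\end{equation}
Since $u\geq2$ we have $\deg M>0$, so that $U^{*}$ is a subspace of $H^{0}(C,N)$. The form $\Omega$ takes vectors that are tangent to $C$ into $M^{-1}$. Hence, if $\tilde{\xi}$ is a local lift of $\xi \in T_{t}B$ along $C$, then the class of $\Omega(\tilde{\xi})$ in $N$ does not depend on the lift. This defines a linear map \[\sigma_{t}:T_{t}B \to H^{0}(C,N).\]

\begin{lem} \label{injective}
After shrinking $B$, the map $T_{t}B \to H^{0}(C_{t},N)/U^{*}$ induced by $\sigma_{t}$ is injective for every $t$.
\end{lem}

\begin{proof}
For $\xi \in T_{t}B$ and $v \in U^{*}$, the equality $\sigma_{t}(\xi)=v$ is equivalent to the vanishing of
\begin{equation} \label{adjoint}
\big(\Omega(\tilde{\xi})-v\big)\wedge\Omega|_{C_{t}} \in H^{0}(C_{t},K_{C_{t}})\otimes{\textstyle\bigwedge^{2}}U^{*}.
\end{equation}
The expression \eqref{adjoint} defines a map of holomorphic vector bundles on $B$, and we shrink $B$ so that it has constant rank. Suppose that its kernel is non-zero, and let $(\xi,v)$ be a nowhere vanishing local section of the kernel. The vector field $\xi$ has no zeros, because $U^{*}$ embeds into $H^{0}(C_{t},N)$. Let $\Delta$ be a small integral disc of $\xi$, with a coordinate $z$ such that $\xi=\partial/\partial z$. On the surface $f^{-1}(\Delta)$, let $\Omega_{1},\ldots,\Omega_{u}$ be the components of the closed form $\Omega-v(z)dz$. They restrict to a basis of $U$ on every fiber, and the vanishing of \eqref{adjoint} means that $\Omega_{i}\wedge\Omega_{j}=0$ for all $i$ and $j$.

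We now follow the argument of Castelnuovo and de Franchis. We have $\Omega_{1}=\alpha\Omega_{2}$ for a meromorphic function $\alpha$, which is non-constant on each fiber. As the forms are closed, we get $d\alpha\wedge\Omega_{2}=0$. Hence $\Omega_{i}=\beta_{i}d\alpha$ for meromorphic functions $\beta_{i}$, and these satisfy $d\beta_{i} \wedge d\alpha=0$. Near a general point of a fiber $C_{z_{0}}$, the pair $(\alpha,z)$ is a system of coordinates, and each $\beta_{i}$ is a holomorphic function of $\alpha$ alone. Therefore every polynomial relation among $\alpha,\beta_{1},\ldots,\beta_{u}$ that holds on $C_{z_{0}}$ holds on an open subset of the surface, and thus on all of it.

It follows that $(\alpha,\beta_{1},\ldots,\beta_{u})$ maps every fiber rationally onto one and the same irreducible algebraic curve. Let $C'$ be the smooth projective model of this curve, and let $\pi_{z}:C_{z} \to C'$ be the resulting morphisms. The rational differentials $\beta_{i}d\alpha$ on $C'$ have holomorphic pullbacks, and are therefore holomorphic. Thus $U\subseteq\pi_{z}^{*}H^{0}(C',K_{C'})$, and primitivity forces every $\pi_{z}$ to be an isomorphism. Then $\Delta$ maps to a point of $\cM_{g}$, which is a contradiction.
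\end{proof}

\subsection{The Gauss Map}

The linear system $U$ maps $C$ onto a non-degenerate curve in $\PP^{u-1}$. Let $\Gamma$ be the normalization of that curve, and let $\varphi:C\to\Gamma$ be the induced map. The sequence \eqref{Ndef} is the pullback of the analogous sequence on $\Gamma$, so that $M=\varphi^{*}M_{0}$ and $N=\varphi^{*}N_{0}$, and we have $U^{*} \subseteq H^{0}(\Gamma,N_{0})$. The following sequence is standard, cf.\ Section~1.4 of \cite{[La]}.

\begin{lem} \label{sequence}
For general points $y_{1},\ldots,y_{u-2}$ of $\Gamma$, with sum $E$, we have $h^{0}(M_{0}(-E))\geq2$, and there is an exact sequence
\begin{equation} \label{Lazarsfeld}
0\to\bigoplus_{j=1}^{u-2}\cO_{\Gamma}(y_{j}) \to N_{0} \to M_{0}(-E)\to0.
\end{equation}
\end{lem}

\begin{proof}
By the general position theorem (see Section~III.1 of \cite{[ACGH]}), a general hyperplane section of our curve is reduced, and any $u-1$ of its points are linearly independent. Hence the sections in $U$ that vanish on $E$ form a 2-dimensional space $U'$, which generates $M_{0}(-E)$. Evaluation maps the sequence $0 \to U' \to U \to U/U'\to0$, tensored with $\cO_{\Gamma}$, onto the sequence $0 \to M_{0}(-E) \to M_{0} \to M_{0}|_{E}\to0$. The three kernels are $M_{0}(-E)^{-1}$, $N_{0}^{*}$, and $\bigoplus_{j}\cO_{\Gamma}(-y_{j})$, and dualizing yields \eqref{Lazarsfeld}.
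\end{proof}

For $y\in\Gamma$ we write $F_{y}$ for the divisor $\varphi^{*}y$, and we let $a$ be the value of $h^{0}(\cO_{C}(F_{y}))$ for general $y$.

\begin{lem} \label{conditions}
Let $L$ be a line bundle on $C$, and assume that $h^{0}(L(-F_{y}))=b\geq1$ for general $y$. Then $h^{0}(L) \geq a+b-1$. If $\Gamma$ has positive genus, then $h^{0}(L) \geq a+b$.
\end{lem}

\begin{proof}
An effective divisor can be written as a sum of two effective divisors in only finitely many ways. Hence the addition map $|F_{y}|\times|L(-F_{y})|\to|L|$ has finite fibers, which gives the first inequality. If $\Gamma$ has positive genus then the map $y\mapsto\cO_{C}(F_{y})$ has finite fibers as well, since $\Gamma$ embeds into its Jacobian and $\varphi^{*}$ has finite kernel there. Letting $y$ vary in a dense open subset of $\Gamma$, we then get a variety of dimension $1+(a-1)+(b-1)$ that maps to $|L|$ with finite fibers. This gives the second inequality.
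\end{proof}

When $\Gamma$ is rational, the weaker inequality in Lemma \ref{conditions} is compensated by a restriction on the image of $\sigma_{t}$. The trace splits $\varphi_{*}\cO_{C}$ as $\cO_{\Gamma}\oplus\cE$, and accordingly we have
\begin{equation} \label{split}
H^{0}(C,\varphi^{*}P)=H^{0}(\Gamma,P) \oplus H^{0}(\Gamma,P\otimes\cE)
\end{equation}
for every vector bundle $P$ on $\Gamma$.

\begin{lem} \label{trace}
After shrinking $B$, the following holds for every $t$. If $\Gamma$ is rational, then for every $\xi \in T_{t}B$ the component of $\sigma_{t}(\xi)$ in $H^{0}(\Gamma,N_{0})$ lies in $U^{*}$.
\end{lem}

\begin{proof}
The indeterminacy locus of the meromorphic map $\cC\dashrightarrow\PP^{u-1}$ defined by $U$ has codimension at least 2, so that it becomes empty after shrinking $B$. Let $\cG$ be the normalization of the image of $\cC$ in $\PP^{u-1} \times B$. Its singular locus also has codimension at least 2. After shrinking $B$ again, $\cG \to B$ is thus a smooth family whose fibers are the curves $\Gamma$, and the maps $\varphi$ are the fibers of a finite holomorphic map $\Phi:\cC\to\cG$. If one fiber of $\cG$ is rational, then all of them are, and we may assume that $\cG=\PP^{1} \times B$.

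The trace of $\Omega$ under $\Phi$ is a holomorphic $U^{*}$-valued 1-form on $\PP^{1} \times B$, and is therefore pulled back from $B$. Hence its value on the tangent vector $(0,\xi)$ at $(y,t)$ is a vector $v \in U^{*}$ that is independent of $y$. If $y$ is not a branch point of $\varphi$, then by definition \[v=\sum_{\varphi(x)=y}\Omega_{x}(\tilde{\xi}_{x}),\] where $\tilde{\xi}_{x}$ is the pre-image of $(0,\xi)$ under $d\Phi_{x}$. Each $\tilde{\xi}_{x}$ is a lift of $\xi$, so the image of the right hand side in the fiber of $N_{0}$ is the value at $y$ of the trace of $\sigma_{t}(\xi)$. The component in question is therefore $v/\deg\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
We shrink $B$ as in Lemmas \ref{injective} and \ref{trace}, fix $t \in B$, and choose the points $y_{j}$ of Lemma \ref{sequence} one after the other in general position. Put $F=\varphi^{*}E$. All the line bundles $M(-F_{y_{1}}-\cdots-F_{y_{j}})$ have non-zero sections, so that Lemma \ref{conditions} can be applied $u-2$ times.

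Assume first that $\Gamma$ has positive genus. The pullback of \eqref{Lazarsfeld} to $C$ and the second inequality of Lemma \ref{conditions} give \[h^{0}(N)\leq(u-2)a+h^{0}(M(-F)) \leq h^{0}(M) \leq g.\] By Lemma \ref{injective} we get $\dim B \leq h^{0}(N)-u \leq g-u$.

Assume now that $\Gamma$ is rational. Lemmas \ref{injective} and \ref{trace} show that $T_{t}B$ embeds into $H^{0}(\Gamma,N_{0}\otimes\cE)$. From \eqref{split} we obtain $h^{0}(\cE(y_{j}))=a-2$ and $h^{0}(M_{0}(-E)\otimes\cE) \leq h^{0}(M(-F))-2$. Tensoring \eqref{Lazarsfeld} with $\cE$ thus yields \[\dim B\leq(u-2)(a-2)+h^{0}(M(-F))-2.\] The first inequality of Lemma \ref{conditions} gives $h^{0}(M(-F)) \leq g-(u-2)(a-1)$, and we conclude that $\dim B \leq g-u$ in this case too.
\end{proof}

\begin{rmk} \label{needprim}
Theorem \ref{local} fails without primitivity. The double covers of genus $g$ of a fixed curve of genus 2 carry two differentials with constant periods and depend on $2g-6$ parameters, which is more than $g-2$ when $g\geq5$.
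\end{rmk}

\section{Dimensions of Compact Subvarieties \label{Dimensions}}

We now combine Proposition \ref{summand} with Theorem \ref{local} to bound families of smooth curves whose Jacobians do not degenerate, and then deduce Theorem \ref{main}.

Let $f:\cC \to S$ be a family of smooth projective curves of genus $g\geq2$ over a smooth irreducible variety, and set $V=R^{1}f_{*}\QQ$. By Torelli's theorem, $\var(V)$ is the dimension of the image of $S$ in $\cM_{g}$. The next lemma will take care of spaces of differentials that are not primitive.

\begin{lem} \label{spread}
After replacing $S$ by a connected \'{e}tale cover of a dense open subset, the following holds. Every surjection from a fiber $C_{t}$ onto a smooth curve of genus at least 2 is the fiber of an $S$-morphism from $\cC$ onto a family $\cC' \to S$ of smooth curves.
\end{lem}

\begin{proof}
The degree of such a surjection and the genus of its target are bounded by the Riemann--Hurwitz formula. The surjections, taken up to isomorphisms of the target, are therefore parametrized by the pullback $Y \to S$ of finitely many Hurwitz spaces. An automorphism of the target that commutes with a surjection is trivial, so that $Y$ carries a universal surjection. The map $Y \to S$ is of finite type, and it has finite fibers by the theorem of de Franchis. Hence $Y_{\mathrm{red}}$ is finite and \'{e}tale (possibly empty) over a dense open subset of $S$, and it becomes a disjoint union of sections over a suitable \'{e}tale cover.
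\end{proof}

\begin{thm} \label{families}
Assume that $V=R^{1}f_{*}\QQ$ is bounded, and that it contains a constant subvariation $V_{0}$ of rank $2c\geq0$. Then \[\var(V)\leq\max\{0,g-c-1\}.\]
\end{thm}

\begin{proof}
We argue by induction on $g-c$, for all genera simultaneously. If $g=c$ then $V$ is constant, so we assume that $g>c$. By Lemma \ref{inherit} we may pull the family back to another base, as long as $\var(V)$ does not change. We can thus assume that $S\to\cM_{g}$ is quasi-finite, so that $\var(V)=\dim S$, that the orthogonal complement of $V_{0}$ contains a simple subvariation $V_{1}$, and that the conclusion of Lemma \ref{spread} holds. If $V_{1}$ is constant, then we apply the induction hypothesis to $V_{0} \oplus V_{1}$.

Otherwise $V_{1}$ is simple, bounded, and non-constant. Over a small ball in $S$, Proposition \ref{summand} provides a subspace $W \subseteq V_{1,\RR}$ of dimension $2k\geq4$ whose period map has rank at most $k-1$. Near a point where this rank is maximal, the fiber of the period map is a submanifold. Let $B$ be a coordinate ball in this fiber, so that
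\begin{equation} \label{leaf}
\dim B\geq\dim S-(k-1).
\end{equation}
The Hodge structure on $V_{0,\RR} \oplus W$ is the same at all the points of $B$. Its $(1,0)$-part is therefore a fixed space $U$, of dimension $c+k\geq2$, that lies in $H^{0}(C_{t},K_{C_{t}})$ for every $t \in B$. If $U$ is primitive for every $t \in B$, then Theorem \ref{local} gives $\dim B \leq g-c-k$, and \eqref{leaf} yields $\dim S \leq g-c-1$.

It remains to treat the case where, for some $t \in B$, the space $U$ is pulled back under a map $C_{t} \to C'$ of degree at least 2. The genus $g'$ of $C'$ then satisfies $c+2 \leq g'<g$. By Lemma \ref{spread}, our map extends to a morphism $\cC\to\cC'$ over $S$. The first cohomology of $\cC'$ is a subvariation $V' \subseteq V$ of rank $2g'$, which is bounded by Lemma \ref{inherit}. Its complexified fiber at $t$ contains $U$ and $\overline{U}$, and hence contains the fiber of $V_{0}$. As both are sub-local systems of $V$, we get $V_{0} \subseteq V'$. Since $g'-c<g-c$, the induction hypothesis gives \[\var(V') \leq g'-c-1.\]

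Let $S_{1}$ be the smooth locus of an irreducible component of a non-empty fiber of the map $S\to\cM_{g'}$, with its reduced structure. Then $\dim S_{1}\geq\dim S-\var(V')$. The restriction of $V$ to $S_{1}$ is bounded, and contains the restriction of $V'$ as a constant subvariation. Since $0<g-g'<g-c$ and $S_{1}\to\cM_{g}$ is quasi-finite, the induction hypothesis gives $\dim S_{1} \leq g-g'-1$. Adding the two bounds we find that $\dim S \leq g-c-2$, which finishes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z\subseteq\cM_{g,n}^{\ct}$ be compact and irreducible. The dual graph of a general curve in $Z$ is a tree. For a vertex $v$ of this tree, let $g_{v}$ be the genus of the corresponding component, and let $n_{v}$ be the number of nodes and marked points on it. As a tree has one edge less than it has vertices, we have
\begin{equation} \label{tree}
\sum_{v}g_{v}=g\qquad\text{and}\qquad\sum_{v}(n_{v}-2)=n-2.
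\end{equation}
The gluing map $\prod_{v}\cM_{g_{v},n_{v}}^{\ct}\to\cM_{g,n}^{\ct}$ is finite, and its image contains $Z$. Choose an irreducible component of the pre-image of $Z$ that maps onto $Z$, and let $Z_{v}$ be its projection to $\cM_{g_{v},n_{v}}^{\ct}$. Each $Z_{v}$ is compact and irreducible, its general point is a smooth curve, and $\dim Z\leq\sum_{v}\dim Z_{v}$.

For $g_{v}\geq1$, the image of $Z_{v}$ in $\cA_{g_{v}}$ is compact, and we claim that it has dimension at most $g_{v}-1$. For $g_{v}=1$ this holds because $\cA_{1}$ is affine. For $g_{v}\geq2$ it is the case $c=0$ of Theorem \ref{families}, applied to a finite cover of a dense open subset of $Z_{v}$ that is smooth and carries a family of curves.

The Jacobian of a curve of compact type is the product of the Jacobians of its components. The image of $Z$ in $\cA_{g}$ therefore has dimension at most $\sum_{g_{v}\geq1}(g_{v}-1) \leq g-1$. Since the Torelli map is proper, every compact irreducible subvariety of $\cT_{g}$ is such an image, and part $(i)$ follows.

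The claim also shows that $\dim Z_{v} \leq g_{v}-1+n_{v}$ if $g_{v}\geq2$, and that $\dim Z_{v} \leq n_{v}-1$ if $g_{v}=1$. If $g_{v}=0$ then $\dim Z_{v} \leq n_{v}-3$. We can write these bounds uniformly as \[\dim Z_{v}\leq\tfrac{3}{2}g_{v}+n_{v}-2-\tfrac{1}{2}|g_{v}-2|.\] Summing over $v$ and using \eqref{tree}, we obtain
\begin{equation} \label{defect}
\dim Z\leq\tfrac{3}{2}g-2+n-\tfrac{1}{2}\sum_{v}|g_{v}-2|.
\end{equation}
This gives the upper bound in part $(ii)$. The sum in \eqref{defect} has the same parity as $g$. Hence if $\dim Z=\lfloor3g/2\rfloor-2+n$, then this sum is 0 for even $g$ and 1 for odd $g$, which is part $(iii)$.

For the lower bound in part $(ii)$ we recall the construction from \cite{[GMST]}. Consider a chain of $\lfloor g/2\rfloor$ curves of genus 2 that carries all the marked points, with a fixed elliptic tail attached if $g$ is odd. The space $\cM_{2}^{\ct}$ contains a compact curve, whose pre-image in $\cM_{2,n_{v}}^{\ct}$ is compact of dimension $1+n_{v}$. The gluing map takes the product of these pre-images onto a compact subvariety of $\cM_{g,n}^{\ct}$, and by \eqref{tree} its dimension is $\lfloor3g/2\rfloor-2+n$.
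\end{proof}

\begin{thebibliography}{GMST}

\bibitem[AC]{[AC]} E. Arbarello, M. Cornalba, \emph{Su una congettura di Petri}, Comment. Math. Helv. 56 (1981), 1--38.

\bibitem[ACGH]{[ACGH]} E. Arbarello, M. Cornalba, P. A. Griffiths, J. Harris, \emph{Geometry of Algebraic Curves, Volume I}, Springer (1985).

\bibitem[CP]{[CP]} A. Collino, G. P. Pirola, \emph{The Griffiths infinitesimal invariant for a curve in its Jacobian}, Duke Math. J. 78 (1995), 59--88.

\bibitem[De]{[De]} P. Deligne, \emph{Vari\'{e}t\'{e}s de Shimura: interpr\'{e}tation modulaire, et techniques de construction de mod\`{e}les canoniques}, Proc. Sympos. Pure Math. 33, Part 2 (1979), 247--289.

\bibitem[Di]{[Di]} S. Diaz, \emph{A bound on the dimensions of complete subvarieties of $\cM_{g}$}, Duke Math. J. 51 (1984), 405--408.

\bibitem[FvdG]{[FvdG]} C. Faber, G. van der Geer, \emph{Complete subvarieties of moduli spaces and the Prym map}, J. Reine Angew. Math. 573 (2004), 117--137.

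\bibitem[GST]{[GST]} V. Gonz\'{a}lez-Alonso, L. Stoppino, S. Torelli, \emph{On the rank of the flat unitary summand of the Hodge bundle}, Trans. Amer. Math. Soc. 372 (2019), 8663--8677.

\bibitem[GK]{[GK]} S. Grushevsky, I. Krichever, \emph{The universal Whitham hierarchy and the geometry of the moduli space of pointed Riemann surfaces}, arXiv:0810.2139.

\bibitem[GMST]{[GMST]} S. Grushevsky, G. Mondello, R. Salvati Manni, J. Tsimerman, \emph{Compact subvarieties of the moduli space of complex abelian varieties}, arXiv:2404.06009.

\bibitem[Ha]{[Ha]} G. Harder, \emph{Bericht \"{u}ber neuere Resultate der Galoiskohomologie halbeinfacher Gruppen}, Jahresber. Deutsch. Math.-Verein. 70 (1968), 182--216.

\bibitem[KS]{[KS]} S. Keel, L. Sadun, \emph{Oort's conjecture for $A_{g}\otimes\CC$}, J. Amer. Math. Soc. 16 (2003), 887--900.

\bibitem[Kr]{[Kr]} I. Krichever, \emph{Real normalized differentials and compact cycles in the moduli space of curves}, preprint (2012).

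\bibitem[La]{[La]} R. Lazarsfeld, \emph{A sampling of vector bundle techniques in the study of linear series}, in: Lectures on Riemann Surfaces, World Scientific (1989), 500--559.

\bibitem[Pi]{[Pi]} G. P. Pirola, \emph{Curves on generic Kummer varieties}, Duke Math. J. 59 (1989), 701--708.

\bibitem[PT]{[PT]} G. P. Pirola, S. Torelli, \emph{Massey products and Fujita decompositions on fibrations of curves}, Collect. Math. 71 (2020), 39--61.

\bibitem[PR]{[PR]} V. Platonov, A. Rapinchuk, \emph{Algebraic Groups and Number Theory}, Academic Press (1994).

\bibitem[Sa]{[Sa]} I. Satake, \emph{Holomorphic imbeddings of symmetric domains into a Siegel space}, Amer. J. Math. 87 (1965), 425--461.

\bibitem[Sch]{[Sch]} W. Scharlau, \emph{Quadratic and Hermitian Forms}, Springer (1985).

\bibitem[ST]{[ST]} J.-P. Serre, J. Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. 88 (1968), 492--517.

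\end{thebibliography}

\end{document}
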